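\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[textwidth=16cm, textheight=24cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{problem}[thm]{Problem}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Bl}{Bl}

\begin{document}

\title{Calabi--Yau threefolds of degree $18$ and $19$ in $\PP^6$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct smooth Calabi--Yau threefolds of degree $18$ and $19$ in $\PP^6$.
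The highest degree known before was $17$, attained by Tonoli's examples. The
threefolds of degree $19$ disprove a conjecture of G.~Kapustka and M.~Kapustka.
Both families are smoothings of a union of two scrolls which meet along a K3
surface of degree $10$. The proof uses no computer calculations.
\end{abstract}
{\small\textbf{MSC classes:} primary: 14J32, secondary: 14J28, 14M07, 14D06.}

\section{Introduction}

This paper links three kinds of subvarieties of $\PP^6$:
\begin{itemize}
\item K3 surfaces of degree $10$ which are double covers of del Pezzo surfaces in two ways,
\item pairs of three-dimensional scrolls with a common anticanonical divisor,
\item Calabi--Yau threefolds of high degree.
\end{itemize}
A \emph{Calabi--Yau threefold} is a smooth complex projective threefold $Y$ with
$\omega_Y\simeq\OO_Y$ and $H^1(\OO_Y)=0$. A \emph{scroll} is a $\PP^1$-bundle over
a smooth surface, embedded so that its fibres are lines. Our result is the following.

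\begin{thm}\label{main}
There exist smooth Calabi--Yau threefolds of degree $18$ and $19$ in $\PP^6$. More precisely:
\begin{enumerate}[label=(\alph*)]
\item There are two scrolls of degree $9$ over the Hirzebruch surface $\FF_1$ whose
union deforms in $\PP^6$ to a Calabi--Yau threefold of degree $18$ with
$h^{1,1}=1$ and $h^{1,2}=16$.
\item There are scrolls of degrees $9$ and $10$, over del Pezzo surfaces of degrees $4$
and $5$, whose union deforms in $\PP^6$ to a Calabi--Yau threefold of degree $19$ with
$h^{1,1}=2$ and $h^{1,2}=11$.
\end{enumerate}
In both cases the scrolls meet exactly along a K3 surface of degree $10$, with normal crossings.
\end{thm}

Calabi--Yau threefolds in $\PP^4$ and $\PP^5$ are complete intersections. In $\PP^6$
they form finitely many families, and the first question of their classification is the following.

\begin{problem}\label{problem}
What are the degrees of Calabi--Yau threefolds in $\PP^6$?
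\end{problem}

Tonoli~\cite{To} used Pfaffian resolutions to produce nondegenerate examples in all degrees
$12\le d\le 17$. G.~Kapustka and M.~Kapustka classified those with $d\le 14$ and proved
$d\le 41$ in \cite{KK1}. Recently Kanazawa~\cite{Ka} improved the bound to $d\le 34$.
Already in degree $17$ the Hartshorne--Rao module has to be special. One of the families
of this degree degenerates to threefolds bilinked to special projections of
$v_2(\PP^3)$, see~\cite{KK3}. Jelisiejew, Kapustka and Kapustka~\cite{JKK} explained these
projections in terms of smoothable schemes of length $8$, and their paper was our
starting point. In degree $18$ bilinkage gave only singular threefolds~\cite{KK3}.

Based on an analogy with del Pezzo surfaces of degree $d-9$, it was conjectured
in~\cite[Sections 1 and 8]{KK2} that $\PP^6$ contains no Calabi--Yau threefold of degree
$d\geq 19$. Existence in degree $18$ was left open there. The companion conjecture on
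canonical surfaces in $\PP^5$ was disproved by Catanese~\cite{Ca}, with a construction
which does not produce threefolds. Theorem~\ref{main} settles the case of degree $18$
and disproves the conjecture on threefolds. Problem~\ref{problem} remains open for $20\le d\le 34$.

We do not look for the equations of the threefolds. If a K3 surface $S\subset\PP^6$ is a
double cover of a surface $B$, then the lines joining conjugate points sweep out a
threefold with anticanonical divisor $S$. Two double covers give a union $X_1\cup X_2$.
Two threefolds in $\PP^6$ containing $S$ usually meet outside $S$ as well. We count these
extra intersections using the lattice $\Pic S$, and we exhibit lattices for which there are none.

Degenerations of this shape were studied by Tyurin~\cite{Ty}. We smooth them by the theorem of
Kawamata and Namikawa~\cite{KN}, following Lee~\cite{Lee}. The closest earlier construction
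is due to Hulek and Ranestad~\cite{HR}, who glued two elliptic scrolls along an abelian
surface to get singular Calabi--Yau threefolds in $\PP^5$. Our treatment of four-secant planes
uses Mukai's rigid bundle~\cite{Mu}, which also underlies O'Grady's involution of the
Hilbert square of $S$, see~\cite{OG}.

In Section~\ref{sec:prelims} we construct the two K3 surfaces.
Subsection~\ref{ssec:scrolls} shows that the associated threefolds are smooth scrolls, and
Subsection~\ref{ssec:meet} shows that they meet only along $S$. In
Subsection~\ref{ssec:smooth} we smooth the union inside $\PP^6$ and deduce Theorem~\ref{main}.

\section{Preliminaries}\label{sec:prelims}

We work over $\mathbb{C}$. For standard facts on K3 surfaces see~\cite{Hu}.

\subsection{K3 surfaces of degree ten}

Let $S$ be a K3 surface with a nef class $H$ such that $H^2=10$. The \emph{degree} of
$v\in\Pic S$ is $H\cdot v$, and $v$ is a \emph{root} if $v^2=-2$. Put
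\[
n(v)=\frac{(H\cdot v)^2}{10}-v^2 .
\]
This is a positive definite form on $\Pic S/\ZZ H$. It detects curves of small degree:
\[
\begin{array}{c|ccccc}
v&\text{elliptic quartic}&\text{line}&\text{conic}&\text{elliptic quintic}&\text{twisted cubic}\\\hline
n(v)&8/5&21/10&12/5&5/2&29/10
\end{array}
\]

\begin{lem}\label{SD}
Suppose that $n(v)>1$ and $n(v)\neq 2$ for all $v\notin\ZZ H$. Then $H$ embeds $S$ in $\PP^6$
and the ideal of $S$ is generated by six quadrics. A root of degree $3$ which has
nonnegative intersection with all lines of $S$ is the class of a smooth rational curve. If $S$
contains no conics, the same is true for roots of degree $4$.
\end{lem}

\begin{proof}
By Saint-Donat~\cite{SD}, the first assertion holds unless there is a class with
$(v^2,H\cdot v)$ equal to $(-2,0)$, $(0,1)$, $(0,2)$, $(0,3)$ or $(2,5)$. These are excluded by assumption.
A root $R$ as in the statement is effective. If it is a sum of lines, then one of them meets
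$R$ negatively. If $R=L+C$ with a line $L$ and a twisted cubic $C$, then $L\cdot C=1$ and $R\cdot L=-1$.
Hence $R$ is irreducible.
\end{proof}

We will also use that a nef and big class on a K3 surface is base point free unless it equals
$kF_0+C_0$, where $F_0$ is an elliptic pencil, $k\ge2$, and the fixed curve $C_0$ is a section of the pencil.

\subsection{Two lattices}\label{ssec:lattices}

Let $B$ be a del Pezzo surface obtained by blowing up one, four or five points of $\PP^2$. We write
$\pair{\ }{\ }$ for the intersection form of $B$ and $K$ for its canonical class. A \emph{conic class}
is the class of a fibre of a conic bundle $B\to\PP^1$. We fix an ample class $M$ on $B$ as follows. On $\FF_1$,
with exceptional curve $e$ and fibre $f$, we put $M=e+2f$. In the other cases we put $M=-K$.

Given two such surfaces, consider the group
\[
\Lambda=\ZZ H\oplus\Pic B_1\oplus\Pic B_2 .
\]
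We make it an even lattice by setting
\[
H^2=10,\qquad H\cdot x=\pair{M_i-2K_i}{x},\qquad x\cdot x'=2\pair{x}{x'}\qquad(x,x'\in\Pic B_i),
\]
and by choosing a pairing between $\Pic B_1$ and $\Pic B_2$. Every $(-1)$-curve of $B_i$ gives a root
of degree $3$. So far only the lattices $\Pic B_i$ matter; the surfaces themselves will be
determined in Lemma~\ref{covers}.

\medskip\noindent\textbf{The lattice $\Lambda_{18}$.}
Both surfaces are $\FF_1$, with bases $e,f$ and $e',f'$, and
\[
e\cdot e'=1,\qquad e\cdot f'=0,\qquad f\cdot e'=2,\qquad f\cdot f'=3.
\]
The class $\Gamma=f'-e$ is a root of degree $2$.

\begin{lem}\label{short18}
The form $n$ is positive definite on $\Lambda_{18}/\ZZ H$. The nonzero vectors with $n\le 29/10$ are
$\pm\Gamma$, $\pm f$, $\pm f'$, $\pm e$, $\pm e'$.
\end{lem}

\begin{proof}
For $v=\alpha e+\beta f+\alpha'e'+\beta'f'$ we have
\[
n(v)=\frac52\Bigl(\beta-\frac{\alpha+\alpha'+\beta'}{5}\Bigr)^2
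+\frac{12}{5}\Bigl(\beta'+\frac{7\alpha-3\alpha'}{12}\Bigr)^2
+\frac{119\alpha^2+18\alpha\alpha'+159\alpha'^2}{60}.
\]
So, up to sign, $(\alpha,\alpha')$ is $(0,0)$, $(1,0)$ or $(0,1)$. The first case gives $f,f'$,
the second gives $e,-\Gamma$, and the third gives $e'$.
\end{proof}

\noindent\textbf{The lattice $\Lambda_{19}$.}
Here $B_1$ has degree $4$ and standard basis $h,e_1,\dots,e_5$, while $B_2$ has degree $5$ and standard
basis $h',e_1',\dots,e_4'$. For $x\in\Pic B_1$ and $y\in\Pic B_2$ put
\[
a=\pair{-K_1}{x},\quad p=\pair{e_4}{x},\quad q=\pair{e_5}{x},\qquad
b=\pair{-K_2}{y},\quad t=\pair{h'}{y},\quad r=\pair{e'_4}{y}.
\]
The pairing is
\begin{equation}\label{pairing19}
x\cdot y=ab+p(t-r)-qt .
\end{equation}
Let $g=2h'-e_1'-e_2'-e_3'-e_4'$ and
\[
L=H-e_5-g,\qquad F=L+e_4,\qquad L'=F-e_4' .
\]
Then $L$ and $L'$ are orthogonal roots of degree $1$, and $F$ is isotropic of degree $4$. Moreover
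\begin{equation}\label{lines}
L\cdot x=a-p,\qquad L\cdot y=t,\qquad L'\cdot x=0,\qquad L'\cdot y=b-r .
\end{equation}

\begin{lem}\label{short19}
The form $n$ is positive definite on $\Lambda_{19}/\ZZ H$. The nonzero vectors with $n\le 12/5$ are
$\pm F$, $\pm L$, $\pm L'$. The discriminant group of $\Lambda_{19}$ has order $2^6\cdot 47$.
\end{lem}

\begin{proof}
Let $x_0$ be the component of $x$ orthogonal to $K_1,e_4,e_5$, and let $y_0$ be the component of $y$
orthogonal to $K_2,h',e_4'$. They lie in the duals of root lattices of types $A_2+A_1$ and $A_2$.
Write $|x_0|^2=-2\pair{x_0}{x_0}$, and likewise for $y_0$. Then
\[
|x_0|^2\ \geq\ \tfrac73,\ \tfrac43,\ 1\quad\text{for}\quad a+p+q\equiv\pm1,\ \pm2,\ 3\pmod 6,
\]
respectively, and $|y_0|^2\ge\frac43$ if $3\nmid b+r$. In the remaining congruence classes these norms
are $0$ or at least $4$. We have
\begin{align*}
-x\cdot x&=-\tfrac13(a+p+q)^2+2p^2+2q^2+|x_0|^2,\\
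-y\cdot y&=-2t^2+2r^2+\tfrac23(3t-r-b)^2+|y_0|^2 .
\end{align*}
Put $s=q+p$ and $z=q-p$, so that $s\equiv z\pmod 2$. Completing squares gives
\begin{equation}\label{sos}
n(x+y)=Q_1(y)+\frac25\Bigl(a-\frac b4+\frac{5r}8\Bigr)^2+\frac23\Bigl(s-\frac a2+\frac{3r}4\Bigr)^2
+\Bigl(z+t-\frac r2\Bigr)^2+|x_0|^2,
\end{equation}
where
\[
Q_1(y)=\frac{47}{60}r^2+\frac5{24}\Bigl(b-\frac{13r}{10}\Bigr)^2+3\Bigl(t-\frac r2-\frac{2b}3\Bigr)^2+|y_0|^2 .
\]
Thus $n$ is positive definite. The sublattice $\ZZ H\oplus\Pic B_1$ has discriminant $2^9$ and
$\det Q_1=\frac{47}{60}\cdot\frac5{24}\cdot3\cdot12=\frac{47}8$. This gives the last assertion.

Suppose $n(x+y)\le 12/5$. If $y=0$ and $x\ne0$, then $n=\frac9{10}a^2-2\pair xx\ge\frac{29}{10}$,
because $\pair xx\le a^2/4$ and $\pair xx\equiv a \pmod 2$. So let $y\neq0$. Up to sign, either $r=0$ and $b\geq0$,
or $r=1$. For $r=1$ the square containing $z$ is at least $1/4$. Then $Q_1\le 43/20$, which forces $3\mid b+1$.
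This leaves four possibilities:
\begin{equation}\label{ylist}
\begin{array}{c|cccc}
(b,t,r)&(1,1,0)&(3,2,0)&(-1,0,1)&(2,2,1)\\\hline
Q_1&15/8&15/8&63/32&31/32
\end{array}
\end{equation}
In the first three cases $|x_0|^2<1$, so $x_0=0$ and $6\mid a+s$.
\begin{itemize}
\item For $(1,1,0)$ we need $z=-1$. Then $a$ is odd, so $a=1$ and $s\equiv-1\pmod 6$. The square containing $s$ is too large.
\item For $(3,2,0)$ we need $z=-2$. Then $a$ is even, so $a=s=0$. We get $x+y=H-L'$.
\item For $(-1,0,1)$ we need $a=-1$, so $s\equiv1\pmod 6$. The square containing $s$ is too large.
\item For $(2,2,1)$ we need $z\in\{-1,-2\}$ and
\[
\tfrac25\bigl(a+\tfrac18\bigr)^2+\tfrac23\bigl(s-\tfrac a2+\tfrac34\bigr)^2+|x_0|^2\le\tfrac{189}{160}.
\]
So $|a|\le1$ and $3\mid a+s$. The solutions are $(a,s)=(0,0)$ and $(1,-1)$, with $x_0=0$.
They give $x+y=H-F$ and $x+y=H-L$.\qedhere
\end{itemize}
\end{proof}

The number $Q_1(y)$ is minus the square of the component of $x+y$ orthogonal to $H$ and $\Pic B_1$.
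The corresponding quantity for $\Pic B_2$ is the minimum of~\eqref{sos} over real $y$. It equals
\begin{equation}\label{Q2}
Q_2(x)=\frac{41}{75}\Bigl(a-\frac{31p+16q}{41}\Bigr)^2+\frac{26p^2+7pq+19q^2}{41}+|x_0|^2 .
\end{equation}

\subsection{The two K3 surfaces}

The lattices $\Lambda_{18}$ and $\Lambda_{19}$ have signatures $(1,4)$ and $(1,11)$. Their discriminant groups
have at most $5$ and $6$ generators. In both cases the rank plus the number of generators is less than $22$.
Hence they embed primitively in the K3 lattice~\cite[Corollary~1.12.3]{Ni}. By surjectivity of the period map,
for $d=18,19$ there is a K3 surface $S$ with $\Pic S=\Lambda_d$. After applying reflections and a sign change, we may assume that $H$ is nef.
We fix such a surface for the rest of the paper.

\begin{corollary}\label{curves}
The class $H$ embeds $S$ in $\PP^6$, with ideal generated by quadrics.
\begin{enumerate}
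\item For $d=18$, the only curves of degree at most $3$ are the conic $\Gamma$ and the cubics $e,e'$.
There are no isotropic classes of degree $1,\dots,4$.
\item For $d=19$, there are no conics and the only lines are $L$ and $L'$. The class $F$ is an elliptic pencil, and its reducible fibres
are $L+e_4$ and $L'+e_4'$.
\end{enumerate}
In both cases the class of every $(-1)$-curve of $B_1$ or $B_2$ is represented on $S$ by a twisted cubic.
\end{corollary}

\begin{proof}
This follows from Lemmas~\ref{SD}, \ref{short18} and~\ref{short19}. For the last assertion note that the numbers~\eqref{lines} are nonnegative on $(-1)$-curves.
\end{proof}

The next statement is what makes the smoothing possible.

\begin{prop}\label{T}
The system $|4H-M_1-M_2|$ on $S$ contains a smooth curve $T$. For $d=18$ it is an irreducible rational curve.
For $d=19$ it is the disjoint union of $L$ and a curve of genus $2$.
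\end{prop}

\begin{proof}
Write $T$ for the class. Let $d=18$. Then $T$ is a root of degree $14$, so it is effective. The class $F_0=2H-f-f'-e'$ is isotropic of
degree $7$, and
\[
F_0\cdot T=1,\qquad F_0\cdot\Gamma=2,\qquad F_0\cdot e=3,\qquad F_0\cdot e'=4 .
\]
Suppose a $(-2)$-curve $C$ has $F_0\cdot C<0$. Reflection in $C$ gives an isotropic class of positive degree at most $7-H\cdot C$.
This forces $C=\Gamma$, a contradiction. So $F_0$ is an elliptic pencil. A reducible fibre would have a component of degree at most $3$,
hence all fibres are irreducible. Therefore $T$ is the class of a section plus $j$ fibres, and $T^2=-2$ gives $j=0$.

Let $d=19$. Consider the roots
\[
A=H-L-(h-e_5),\qquad A'=H-L-(2h-e_1-e_2-e_3-e_5),\qquad R=H-h'+e_4'
\]
of degrees $3,3,4$. Then
\[
T-L=A+A'+L+L'+R .
\]
By~\eqref{pairing19} and~\eqref{lines}, each of $A,A'$ has intersection $1$ with each of $L,L',R$, and the other pairs
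among these five roots are orthogonal. By Lemma~\ref{SD} all five are smooth curves. Their intersections with $T-L$ are
$1,1,0,0,0$. So $T-L$ is nef, of square $2$, and orthogonal to $L$. It is not of the form $2F_0+C_0$, because the reduced divisor above stays
connected after removing any one component. Thus $|T-L|$ is base point free. Its general member is a smooth curve of genus $2$ disjoint from $L$.
\end{proof}

\section{Unions of two scrolls in $\PP^6$}

\subsection{Double covers and scrolls}\label{ssec:scrolls}

\begin{lem}\label{covers}
For $i=1,2$ there is a del Pezzo surface $B_i$ and a morphism $\pi_i\colon S\to B_i$ of degree $2$ such that $\pi_i^*$ is the
inclusion $\Pic B_i\subset\Lambda_d$. These morphisms are finite, except that for $d=19$ the morphism $\pi_1$ contracts the line $L'$ and nothing else.
\end{lem}

\begin{proof}
Drop the index $i$ and let $h,e_1,\dots$ be a standard basis of $\Pic B$. The classes $h-e_j$ are nef on $S$. Indeed, for $d=18$ they are
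isotropic of minimal degree, and for $d=19$ they are sums of two twisted cubics meeting twice. So they are elliptic pencils, and $h=(h-e_j)+e_j$ is nef of square $2$.

Suppose $h=2F_0+C_0$. From $h\cdot(h-e_j)=2$ we get $F_0\cdot(h-e_j)\le1$. Distinct elliptic pencils meet at least twice, so $F_0=h-e_j$.
This contradicts $h\cdot F_0=1$. Thus $|h|$ defines a morphism $S\to\PP^2$ of degree $2$. The pencil $e_j+|h-e_j|$ is the pullback of the
pencil of lines through a point, and the ideal of this point generates $\OO_S(-e_j)$. Hence the morphism factors through the blow-up $B$
of these distinct points. For $d=19$ we have $3\pair{-K}{C}=H\cdot\pi^*C>0$ for all curves $C\subset B$, so $B$ is a del Pezzo surface.

A contracted curve is a root $v$ orthogonal to $\Pic B$. For $d=18$ it is a component of a reducible fibre of degree $5$, so it is one of
$\Gamma,e,e'$. None of these is orthogonal to $f$ or to $e'$.

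For $d=19$ write $v=\lambda H+x+y$. Orthogonality to $\Pic B_1$ means
\[
-(3\lambda+b)K_1+(t-r)e_4-te_5+2x=0,
\]
so $t$ and $r$ are even. Also $Q_1(y)\le2$. By the list~\eqref{ylist}, $y=0$ or $y=\pm(g+e_4')$. So $v$ differs from $0$ or $\pm L'$ by a multiple of $2H+3K_1$,
which has square $-32$. The only roots of this form are $\pm L'$. The line $L'$ is contracted by~\eqref{lines}.

Orthogonality to $\Pic B_2$ means
\[
-(3\lambda+a)K_2+p(h'-e_4')-qh'+2y=0,
\]
so $p$ and $q$ are even. Now $Q_2(x)\le 2$ and~\eqref{Q2} give $p=0$ and $q\in\{0,\pm2\}$. If $q=\pm2$, then $a=\pm1$ with the same sign, so $|x_0|^2\geq1$ and $Q_2>2$.
If $q=0$, then $x=0$. In this case $v$ is a multiple of $2H+3K_2$, which has square $-50$, so $v$ is not a root.
\end{proof}

Let $\pi\colon S\to B$ be one of these morphisms and put $E=\pi_*\OO_S(H)$. This is a vector bundle of rank $2$ and $R^1\pi_*\OO_S(H)=0$. Near the image of a contracted line this holds
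because $H\cdot L'=1$: the direct image of $\OO_S(H)$ on the nodal double cover of $B$ is reflexive.
Since $\det\pi_*\OO_S=K$, we have
\[
c_1(E)=\pi_*H+K=M-K .
\]
Let $\rho\colon X=\PP(E)\to B$ be the bundle of one-dimensional quotients. We denote its tautological class by $H$ and omit $\rho^*$ from the notation.
Then $H^j(X,H-x)=H^j(S,H-x)$ for $x\in\Pic B$. The surjection $\pi^*E\to\OO_S(H)$ embeds $S$ in $X$, as $H$ is very ample on $S$. By adjunction
\[
S\in|2H-M|=|-K_X| .
\]
Every curve $Z\subset X$ satisfies
\begin{equation}\label{positive}
H\cdot Z>0 .
\end{equation}
Otherwise $Z$ is not a fibre, so $S\cdot Z<0$ and $Z\subset S$, where $H$ is ample.

On $X$ we have $H^2\cdot x=\pair{M-K}{x}$, and $H^2\cdot S=10$ determines $H^3$. Let $N=2H-M\in\Pic S$ be the normal class of $S$ in $X$. The invariants are:
\begin{equation}\label{table}
\begin{array}{c|ccc}
B&H^3&H\cdot N&N^2\\\hline
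\FF_1&9&7&-6\\
\text{del Pezzo of degree }4&9&8&0\\
\text{del Pezzo of degree }5&10&5&-10
\end{array}
\end{equation}

\begin{prop}\label{embedding}
The system $|H|$ embeds $X$ as a scroll in $\PP^6$ containing $S$.
\end{prop}

\begin{proof}
Each fibre of $\rho$ meets $S$ in length at least $2$. So $|H|$ is base point free and embeds the fibres. Suppose that it maps a length two subscheme $\eta\subset X$
to a point. Then $\bar\eta=\rho(\eta)$ has length two and $H^0(E)\to H^0(E|_{\bar\eta})$ is not surjective. By~\eqref{positive}, on every smooth rational curve of $B$ the bundle $E$
is a sum of line bundles of positive degree.

\smallskip\noindent\emph{The case $B=\FF_1$.}
Let $h=e+f$ and choose $C\in|h|$ containing $\bar\eta$. The class $H-h$ has degree $2$ and square $-4$, so it is not effective. By Riemann--Roch $H^1(E(-h))=0$.
It suffices to show that $H^1(C,\II_{\bar\eta}\otimes E|_C)=0$. This is clear if $\bar\eta$ lies on a component of $C$. Otherwise $C$ has two components and $\bar\eta$ is a Cartier divisor
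of degree one on each. Then $E|_C(-\bar\eta)$ is globally generated on both components, so it has no $H^1$.

\smallskip
Now let $B$ have degree $4$ or $5$. The preimage of a $(-1)$-curve $\ell$ is a twisted cubic, which is linearly normal. So $H^0(E)\to H^0(E|_\ell)$ is onto, and $\bar\eta$ lies on no $(-1)$-curve.
Two conic classes with $\pair{f}{f'}=1$ define a blow-down $B\to\PP^1\times\PP^1$. Hence at least one of the pencils $|f|$, $|f'|$ separates $\bar\eta$.

For a conic class $f$, the root $R_f=H-f$ has degree $4$ and $h^0(R_f)=1$. Let $s_f$ be the corresponding section of $E(-f)$ and let $D_f\in|H-f|$ be its divisor on $X$.
Then $D_f\cap S=R_f$. The space $s_f\cdot H^0(f)\subset H^0(H)$ does not separate $\eta$. Therefore
\begin{equation}\label{contain}
\eta\subset D_f\quad\text{whenever $|f|$ separates $\bar\eta$.}
\end{equation}

\smallskip\noindent\emph{The case of degree $4$.}
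The five conic classes with $\pair{f}{e_4}=1$ meet pairwise once. By~\eqref{lines} and Lemma~\ref{SD}, their curves $R_f$ are irreducible. They are pairwise orthogonal, hence disjoint.
Choose three of these classes $f_1,f_2,f_3$ which separate $\bar\eta$, and write $s_i$ and $D_i$ for the sections and divisors.

For $i\ne j$ the scheme $D_i\cap D_j$ misses $S$. So it contains no fibre, and each curve $Z$ in it has even degree $M\cdot Z=2H\cdot Z$. It maps bijectively onto the zero locus $C_{ij}$ of $s_i\wedge s_j$.
Hence $C_{ij}$ contains no curve of odd anticanonical degree. In particular $C_{ij}\neq B$. Its class is $\bar f_i+\bar f_j$, where $\bar f_i=-K-f_i$ is again a conic class.
Therefore $C_{ij}$ is either irreducible or a sum of two irreducible conics. In the second case the conics have classes $\bar f_i$ and $\bar f_j$, since
$\pair{C_{ij}}{\bar f_i}=\pair{C_{ij}}{\bar f_j}=1$.

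It follows that $C_{12},C_{13},C_{23}$ have no common component, so $D_1\cap D_2\cap D_3$ is finite. But
\[
D_1\cdot D_2\cdot D_3=9-3\cdot4+3=0 .
\]
So the intersection is empty, contradicting~\eqref{contain}.

\smallskip\noindent\emph{The case of degree $5$.}
There are five conic classes $g_1,\dots,g_5$, meeting pairwise once. By~\eqref{contain} it suffices to prove that any four of the maps $s_{g_i}\colon\OO(g_i)\to E$ together generate $E$.

Let $\UU$ be the tautological subbundle on $B\subset\operatorname{Gr}(2,5)$. For each $i$ there is an exact sequence
\begin{equation}\label{taut}
0\to\OO(K+g_i)\to\UU\to\OO(-g_i)\to0 .
\end{equation}
The collection $(\OO,\UU^\vee,\OO(-K-g_1),\dots,\OO(-K-g_5))$ is full and exceptional, and its last five members are mutually orthogonal~\cite{KaNo}.
Dualizing and applying the Serre functor, we get the full exceptional collection $(\UU,\OO,\OO(g_1),\dots,\OO(g_5))$.

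We claim that $G=\pi^*\UU(H)$ has no cohomology. By~\eqref{taut} we have $\chi(G)=0$, $H^2(G)=0$ and $c_2(G)=-1$. The class $H+K+g_i$ has degree $1$ and square $-6$, so it is not effective.
Hence the zeros of a nonzero section of $G$ lie on every $R_{g_i}$. One of these five distinct quartics is the irreducible curve $R$ from the proof of Proposition~\ref{T}.
So the zero scheme is finite, which contradicts $c_2(G)<0$. This proves the claim.

Since $\UU^\vee(K)=\UU$, Serre duality gives $\operatorname{Ext}^*(E,\UU)=0$. So $E$ lies in the subcategory generated by $\OO$ and the $\OO(g_i)$.
As $\operatorname{Ext}^*(\OO(g_i),E)=H^*(S,R_{g_i})$ is spanned by $s_{g_i}$, the cone of $\bigoplus\OO(g_i)\to E$ is a sum of shifts of $\OO$. By~\eqref{positive} the bundle $E$ has no trivial quotient.
We obtain an exact sequence
\[
0\to\OO^3\to\bigoplus_{i=1}^5\OO(g_i)\to E\to0 .
\]
The quotient of $E$ by the four summands with $i\ne j$ is the cokernel of a map $\OO^3\to\OO(g_j)$. If it is nonzero, it restricts to a trivial line bundle on some member of $|g_j|$.
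This contradicts~\eqref{positive}.
\end{proof}

\subsection{The intersection of the scrolls}\label{ssec:meet}

We now have two scrolls $X_1,X_2\subset\PP^6$ containing $S$. The pairings in Subsection~\ref{ssec:lattices} were chosen to make two intersection numbers vanish. The first one counts common fibres.

\begin{lem}\label{nocommon}
No line is a fibre of both $X_1$ and $X_2$.
\end{lem}

\begin{proof}
A common fibre would contain a length two subscheme of $S$ mapped to a point by $\varphi=(\pi_1,\pi_2)\colon S\to B_1\times B_2$. There are finitely many such subschemes.
Indeed, a one-dimensional family of them would sweep out a nonzero cycle $\pi_2^*C_2$, equal to some $\pi_1^*C_1$ up to a multiple of the contracted line.
This is impossible, because the sum $\Pic B_1+\Pic B_2$ is direct, and so is $\Pic B_1+\Pic B_2+\ZZ L'$ for $d=19$.

Thus the double point scheme of $\varphi$ is finite. Let $\phi\in\Pic B_1\otimes\Pic B_2$ be the tensor of the pairing. The class $\varphi_*[S]$ has square $8+\phi^2$.
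By the double point formula~\cite[Section~9.3]{Fu}, the scheme is empty provided that
\[
8+\phi^2=2\chi_{\mathrm{top}}(B_1)+2\chi_{\mathrm{top}}(B_2)+K_1\cdot K_2-24 .
\]
For $d=18$, using the bases $e+f,e$ and $e'+f',e'$, we get $\phi^2=36-9-1+1=27$ and $K_1\cdot K_2=43$. Both sides equal $35$. For $d=19$ we have
\[
\phi=K_1\otimes K_2+e_4\otimes(h'-e_4')-e_5\otimes h',\qquad \phi^2=17,\qquad K_1\cdot K_2=19 .
\]
Both sides equal $25$.
\end{proof}

The second number counts the remaining intersection points. To know that there are finitely many of them, we need to describe the four-secant planes of $S$.
Call a nonzero effective divisor $D$ on $S$ \emph{special} if $H\cdot D\le5$ and $D^2\geq H\cdot D-4$. Since $D^2$ is even, such a divisor has $n(D)\le12/5$.
So for $d=18$ it is $\Gamma$, and for $d=19$ it is $L$, $L'$ or a member of $|F|$.

\begin{lem}\label{mukai}
Up to isomorphism, $S$ carries at most one $H$-slope stable bundle $V$ of rank $2$ with $c_1=H$ and $c_2=4$. The divisorial part of the zero scheme of a nonzero section of $V$ is zero or special.

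Let $\Pi$ be a plane such that $W=S\cap\Pi$ is a finite complete intersection of two conics. Then $W$ is the zero scheme of a section of $V$, or else $d=19$ and $W$ lies on a member of $|F|$.
\end{lem}

\begin{proof}
Two such bundles have $\chi(V,V')=2$. So there is a nonzero map between them in one direction, and it is an isomorphism by stability. If a section has divisorial zeros $D$, then $H\cdot D<5$ and
$0\le c_2(V(-D))=4-H\cdot D+D^2$.

Every length three subscheme of $W$ spans $\Pi$. Hence the Serre construction gives a bundle
\[
0\to\OO_S\to V_W\to\II_W(H)\to0 .
\]
Suppose it is not stable. Then it has a saturated subsheaf $\OO_S(H-D)$ with $H\cdot D\le5$. This subsheaf maps nontrivially to $\II_W(H)$, so we may take $D$ effective and containing $W$.
Moreover $D\cdot(H-D)\le c_2(V_W)=4$, so $D$ is special. It is not a line or a conic, since $S\cap\Pi$ is finite.
\end{proof}

\begin{prop}\label{meet}
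The scheme $X_1\cap X_2$ equals $S$. Hence $X_1\cup X_2$ has normal crossings.
\end{prop}

\begin{proof}
Let $\tilde X_i\simeq X_i$ be the strict transforms in $\Bl_S\PP^6$. We have to show that they are disjoint. The normal bundle $\mathcal N$ of $S$ in $\PP^6$ has $c_1=7H$ and $c_2=186$.
By the blow-up formula~\cite[Theorem~6.7]{Fu},
\begin{align*}
\tilde X_1\cdot\tilde X_2&=\deg X_1\deg X_2-\int_S\frac{c(\mathcal N)}{(1+N_1)(1+N_2)}\\
&=\deg X_1\deg X_2-186+7H\cdot(N_1+N_2)-N_1^2-N_2^2-N_1\cdot N_2 .
\end{align*}
We have $M_1\cdot M_2=17$ for $d=18$ and $M_1\cdot M_2=19$ for $d=19$. In both cases $N_1\cdot N_2=5$. By~\eqref{table}, the intersection numbers are
\[
81-186+98+12-5=0\qquad\text{and}\qquad 90-186+91+10-5=0 .
\]
So it is enough to show that $\tilde X_1\cap\tilde X_2$ is finite.

Suppose it contains an irreducible curve $Z$. The quadrics through $S$ define a morphism $\psi\colon\Bl_S\PP^6\to\PP^5$. On $\tilde X_i$ it is given by sections of $2H-S=M_i$. So it factors through a finite
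morphism $B_i\to\PP^5$. By Lemma~\ref{nocommon}, $Z$ is not contracted by $\psi$. Thus it maps onto curves in both $B_1$ and $B_2$.

For general $z\in Z$ let $\ell_1,\ell_2$ be the fibres through $z$. They are distinct, are not contained in $S$, and span a plane $\Pi$. They have the same image under $\psi$, so a quadric through $S$
contains one of them if and only if it contains the other. Hence the quadrics through $S$ cut on $\Pi$ either a single conic, or a pencil spanned by $\ell_1\cup\ell_2$ and a conic containing neither line.
In the first case $d=18$ and the conic is $\Gamma$. If this happened for general $z$, then $\Gamma$ would be the full preimage of a curve in $B_1$. But no nonzero multiple of $\Gamma$ lies in $\Pic B_1$. Thus $W_z=S\cap\Pi$ is a
complete intersection of two conics, with cycle
\begin{equation}\label{cycle}
[W_z]=[\ell_1\cap S]+[\ell_2\cap S].
\end{equation}
We go through the two alternatives of Lemma~\ref{mukai}.

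Suppose that $d=19$ and the general $W_z$ lies on a member of $|F|$. Then the determinant of $H^0(F)\otimes\OO_{B_i}\to\pi_{i*}\OO_S(F)$ vanishes on the image of $Z$. This determinant is a section
of $\pi_{i*}F+K_i$, which by~\eqref{lines} equals $e_4$ for $i=1$ and $e_4'$ for $i=2$. It is nonzero, because the pencil $|F|$ is not pulled back from $B_i$. Hence $W_z$ meets both cubics $e_4$ and $e_4'$.
They lie in different fibres of $|F|$, a contradiction.

So the general $W_z$ is the zero scheme of a section of $V$. After replacing $Z$ by a smooth curve $Z'$ finite over it, these sections define a morphism from $Z'$ to the projective space of sections of $V$.
It has degree $m>0$, since $W_z$ varies. We get a section of $\mathcal L\boxtimes V$ on $Z'\times S$, with $\deg\mathcal L=m$. Its zero scheme has dimension one, so it represents
$c_2(\mathcal L\boxtimes V)$ and pushes forward to the class $mH$ on $S$.

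Let $C_i$ be the push-forward of $[Z']$ to $B_i$. It is a positive multiple of an irreducible curve. By~\eqref{cycle}, the components of the zero scheme which dominate $Z'$ push forward to $C_1+C_2\in\Pic S$, up to a multiple of the contracted line.
The other components map to components of special divisors.

For $d=18$ we get $mH\in C_1+C_2+\ZZ\Gamma\subset\Pic B_1\oplus\Pic B_2$, which is absurd.

For $d=19$ we get $mH-C_1-C_2\in\ZZ L+\ZZ e_4+\ZZ e_4'$. Since $H=L+e_5+g$, this means
\[
C_1=me_5+\alpha e_4,\qquad C_2=mg+\beta e_4'
\]
for some integers $\alpha,\beta$. Here $\alpha=0$, as $C_1$ is a multiple of an irreducible curve, and $\beta=\pair{g}{C_2}\geq0$. The degree of $\psi^*\OO(1)$ on $Z'$ equals both $\pair{M_1}{C_1}=m$ and $\pair{M_2}{C_2}=2m+\beta$.
This contradiction finishes the proof.
\end{proof}

\subsection{Smoothing the union}\label{ssec:smooth}

We use the following case of~\cite[Theorem~4.2]{KN}. For this formulation and for the Hodge numbers see~\cite[Theorem~7.1 and Corollary~7.2]{Lee}.

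\begin{thm}[Kawamata--Namikawa, Lee]\label{KN}
Let $Y_0=Y_1\cup Y_2$ be a projective normal crossing union of two smooth threefolds with $H^1(\OO_{Y_i})=0$. Assume that $S=Y_1\cap Y_2$ is a K3 surface, anticanonical in both, and that
$N_{S/Y_1}\otimes N_{S/Y_2}\simeq\OO_S$. Then $Y_0$ is the central fibre of a proper flat family $\YY\to\Delta$ over a disc, with $\YY$ smooth, whose other fibres $Y_\tau$ are Calabi--Yau threefolds. Moreover
\[
h^{1,1}(Y_\tau)=b_2(Y_1)+b_2(Y_2)-k-1,\qquad h^{1,2}(Y_\tau)=21+h^{1,2}(Y_1)+h^{1,2}(Y_2)-k,
\]
where $k$ is the rank of the image of $H^2(Y_1,\ZZ)\oplus H^2(Y_2,\ZZ)\to H^2(S,\ZZ)$.
\end{thm}

It remains to put the pieces together and to check that the smoothing takes place inside $\PP^6$.

\begin{proof}[Proof of Theorem~\ref{main}]
By Propositions~\ref{embedding} and~\ref{meet}, $X_0=X_1\cup X_2\subset\PP^6$ is a normal crossing union of two scrolls along $S$. Its degree is $d$ by~\eqref{table}.
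Let $T\in|N_1+N_2|$ be the smooth curve of Proposition~\ref{T}. Put $Y_1=\Bl_TX_1$ and $Y_2=X_2$. The strict transform of $S$ is anticanonical in $Y_1$, with normal class $N_1-T=-N_2$.
Glue $Y_1$ and $Y_2$ along $S$ to get $Y_0$, with a morphism $\nu\colon Y_0\to X_0$.

For $m\gg0$ the classes $mH+S$ on $Y_1$ and $mH-S$ on $Y_2$ are ample, and they agree on $S$. So $Y_0$ is projective and Theorem~\ref{KN} gives a smoothing $\YY\to\Delta$. We shrink $\Delta$ whenever needed.

From the sequence $0\to\OO_{Y_0}\to\OO_{Y_1}\oplus\OO_{Y_2}\to\OO_S\to0$ and its twist by $H$ we obtain
\[
H^1(\OO_{Y_0})=H^2(\OO_{Y_0})=H^1(Y_0,H)=0,\qquad h^0(Y_0,H)=7,
\]
as well as $\nu_*\OO_{Y_0}=\OO_{X_0}$ and $R^1\nu_*\OO_{Y_0}=0$. Hence $H$ and its sections extend to $\YY$. They define a morphism $\Phi\colon\YY\to\PP^6\times\Delta$ which extends $\nu$.

The bundle $\OO_\YY(mH+Y_2)$ restricts to the ample class on $Y_0$ found above. On $Y_\tau$ with $\tau\ne0$ it restricts to $mH$. Since ampleness is open, $\Phi$ is finite over $\tau\neq0$.

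Now apply $\Phi_*$ to $0\to\OO_\YY\xrightarrow{\tau}\OO_\YY\to\OO_{Y_0}\to0$. By Nakayama's lemma $R^1\Phi_*\OO_\YY=0$, and so
\[
\Phi_*\OO_\YY/\tau\,\Phi_*\OO_\YY=\OO_{X_0}.
\]
By Nakayama's lemma again, $\OO_{\PP^6\times\Delta}\to\Phi_*\OO_\YY$ is surjective. Thus $\Phi$ is a closed embedding over $\tau\ne0$, and its image is a flat family with central fibre $X_0$.
So $Y_\tau\subset\PP^6$ is a smooth Calabi--Yau threefold of degree $d$.

Finally, $k$ is the rank of $\Lambda_d$ and $h^{1,2}(Y_2)=0$. For $d=18$ we have $k=5$, $b_2(Y_1)=4$, $b_2(Y_2)=3$ and $h^{1,2}(Y_1)=0$. This gives $(h^{1,1},h^{1,2})=(1,16)$.
For $d=19$ we have $k=12$, $b_2(Y_1)=9$, $b_2(Y_2)=6$ and $h^{1,2}(Y_1)=2$. This gives $(h^{1,1},h^{1,2})=(2,11)$.
\end{proof}

The resulting Euler characteristics $-30$ and $-18$ agree with the value $-d^2+49d-588$ which the double point formula prescribes for a nondegenerate Calabi--Yau threefold of degree $d$ in $\PP^6$, see~\cite{To}.

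\end{document}
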